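\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{defn}{Definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\renewcommand{\H}{{\mathbb H}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\chat}{\widehat{\mathbb C}}
\newcommand{\calq}{{\mathcal Q}}
\newcommand{\cald}{{\mathcal D}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
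\DeclareMathOperator{\Teich}{Teich}

\title{Compactness of stable components of transcendental functions of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study maps of finite type that have as many non-repelling cycles as their singular values allow. The maps in a shell component are of this kind. The multipliers of their attracting cycles can be moved by quasiconformal deformation, and we ask whether the map can degenerate when these multipliers reach the unit circle. We prove that a transcendental entire function never does, whatever its growth, the number of its singular values or the number of multipliers that move. This was conjectured for exponential maps by Eremenko and Lyubich and by Baker and Rippon, and proved in that case by Rempe and Schleicher. For meromorphic and rational maps we prove that degeneration forces a multiplicative relation of bounded order between the limiting multipliers. In particular, in every shell component all internal rays end at non-degenerate maps, except possibly those in a discrete set of rational angles. For entire slices there are no exceptions.
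\end{abstract}

\section{Introduction}

A transcendental entire or meromorphic function $f$ is of \emph{finite type} if it has finitely many critical and asymptotic values. We also count rational maps of degree at least two as maps of finite type. The parameter space of such a map is its \emph{natural family} $M_f$ \cite{EL,ABF1}. It consists of the holomorphic maps $\chi\circ f\circ\psi^{-1}$, where $\chi$ and $\psi$ are quasiconformal homeomorphisms of $\chat$ which, in the transcendental case, fix $\infty$. A sequence \emph{converges in $M_f$} if it can be written in this form with $\chi_n$ and $\psi_n$ uniformly quasiconformal and converging to homeomorphisms. Thus singular values do not collide in the limit, and the limit has the same covering structure as $f$.

Fagella and Keen \cite{FK} studied one-dimensional \emph{dynamically natural slices} of these spaces. Such a slice has one free asymptotic value, and the other singular values are accounted for by attracting or parabolic cycles of constant multiplier. A \emph{shell component} $\Omega$ is a component of the set of parameters where the free asymptotic value is attracted to a further cycle. Let $\H$ be the left half plane. If $\Omega$ is simply connected, there is a conformal map $\varphi:\H\to\Omega$ such that this cycle has multiplier $e^w$ at the parameter $\varphi(w)$. By \cite[Theorem D]{FK}, $\varphi$ extends continuously to the boundary as a map into the sphere. That theorem leaves open whether an internal ray, along which the multiplier tends to the unit circle, can end at infinity. The boundedness conjecture in \cite[Section 6]{FK} predicts that it cannot when $\infty$ is not an asymptotic value and the period is at least two.

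The question is already hard for $e^z+\la$. There a negative answer means that the boundary in $\C$ of each hyperbolic component is connected. This was conjectured by Eremenko and Lyubich and by Baker and Rippon, and proved by Rempe and Schleicher \cite{RS} through a detailed analysis of the combinatorics of the exponential parameter plane. The other transcendental results that we know of also concern explicit families; see \cite{CJK,CK,ABF2,QW}. For rational maps, boundedness of hyperbolic components was proved in degree two by Epstein \cite{E2}, for bicritical maps by Nie and Pilgrim \cite{NP}, and for Sierpi\'nski carpet components of disjoint type by Dudko and Luo \cite{DL}, in the first two cases under conditions on the periods.

In this paper we treat all maps of finite type at once, and we let several multipliers move. A singular value is \emph{trapped} if its orbit lands on a superattracting cycle. Let $N$ be the number of singular values that are not trapped, where $\infty$ is not counted if $f$ is transcendental. By Epstein's form of the Fatou--Shishikura inequality \cite{E1} (see Lemma \ref{iso}), $f$ has at most $N$ non-repelling cycles with non-zero multiplier.

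\begin{defn}[Saturated map]
We say that $f$ is \emph{saturated} if it has exactly $N$ non-repelling cycles $C_1,\dots,C_N$ with non-zero multiplier.
\end{defn}

The word is borrowed from Geyer \cite{G}, who uses it in a slightly different sense. Maps in shell components are saturated. So are hyperbolic maps in which each singular value is attracted to a cycle of its own.

Let $f$ be saturated, and suppose that $C_1,\dots,C_k$ are attracting, where $1\le k\le N$. The standard quasiconformal deformation in their basins gives maps $f_w\in M_f$, $w\in\H^k$. The cycle $C_j$ of $f_w$ has multiplier $e^{w_j}$ for $j\le k$, and the other multipliers do not change. The construction and its normalization are recalled in Section \ref{deform}. Our main result is the following.

\begin{thmA}
Let $f$ be a saturated transcendental entire function of finite type.
\begin{enumerate}[\rm (a)]
\item For every bounded set $X\subset\H^k$, the family $\{f_w: w\in X\}$ is relatively compact in $M_f$.
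\item If $k=1$, then $w\mapsto f_w$ extends to a continuous map from the closed half plane $\{\Re w\le0\}$ to $M_f$.
\end{enumerate}
\end{thmA}

Nothing is assumed about the growth of $f$ or the shape of its tracts. The constants in the estimate behind (a) depend only on the number of points in the singular set, the cycles and the trapped orbits.

When $f$ has poles, degeneration does occur (Example \ref{tan}). We show that it requires a resonance.

\begin{thmB}
Let $f$ be a saturated entire, meromorphic or rational map of finite type. There is an integer $L$, depending only on $N$ and on the number of points in the cycles $C_j$ and the trapped singular orbits, with the following property. Let $w^*\in\C^k$ with all $\Re w^*_j\le0$. Set $\rho_j=e^{w_j^*}$ for $j\le k$, and let $\rho_j$ be the multiplier of $C_j$ for $j>k$. Suppose that
\[
\rho_i^{\,l}\rho_j^{\,m}\ne1\qquad\text{for all } i\le N,\quad j\le k,\quad 0\le l\le L,\quad 1\le m\le L .
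\]
Then $f_w$ converges in $M_f$ as $w\to w^*$. The cycles $C_j$ converge to distinct cycles of the limit map, with the same periods and with multipliers $\rho_j$.
\end{thmB}

There is no Diophantine condition, so the limit may have Cremer cycles. As far as we know, Theorem B is new for rational maps as well, since it assumes nothing about the topology of the Julia set.

Which end of a slice $\Lambda$ is placed at infinity depends on how its maps are normalized. To state our results in terms of the parameter, we call $\Lambda$ \emph{complete} if a path in $\Lambda$ converges in $\Lambda$ whenever the corresponding maps, after affine conjugation, converge in their natural family.

\begin{corC}
Let $\Omega$ be a simply connected shell component of a dynamically natural slice $\Lambda$. There is an integer $L'$ such that, for every real $\theta\notin\frac1{L'}\Z$, the maps along the internal ray of angle $\theta$ converge in their natural family, after affine conjugation, as the multiplier tends to $e^{2\pi i\theta}$. If the maps are entire, this holds for every real $\theta$.

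If $\Lambda$ is complete, these rays land in $\Lambda$. If it is complete and entire, then $\partial\Omega\cap\C$ is a single curve tending to infinity in both directions.
\end{corC}

For meromorphic slices this does not settle the whole boundedness conjecture. We do not treat the virtual center, nor the angles in $\frac1{L'}\Z$.

The proofs bound the speed of $f_w$ in the Teichm\"uller space of a finite set. We use the push-forward operator on quadratic differentials with double poles along cycles, and its mass balance, both due to Epstein \cite{E1}. Related formulas for derivatives of multipliers were given by Levin \cite{L}. These tools show that the multipliers are local coordinates. Our contribution is to make this statement uniform over all maps, with no a priori compactness. We do so by taking limits of inverse branches and of differentials, never of the maps themselves. Limits of quadratic differentials were used for exponential Thurston maps by Hubbard, Schleicher and Shishikura \cite{HSS}. Near parabolic parameters of entire maps a separate argument gives a bound on the speed that is still integrable.

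Section \ref{setup} reduces both theorems to estimates on quadratic differentials, and Section \ref{branches} contains the lemma on inverse branches that is common to them. Theorems A and B are proved in Sections \ref{entire} and \ref{general}. Section \ref{shell} returns to shell components, and Section \ref{examples} contains examples.

\section{Preliminaries and Setup}\label{setup}

\subsection{Marked points}

Let $f$ be saturated and put $C=C_1\cup\dots\cup C_N$. Let $S$ be the set of singular values, with $\infty$ added if $f$ is transcendental. A \emph{marking} is a finite set $A$ with at least three points such that
\begin{itemize}
\item $A$ contains $C$, the trapped singular orbits and, if $f$ is transcendental, the point $\infty$;
\item $f$ sends every point of $A$ at which it is defined into $A$.
\end{itemize}
Given a marking, put $B=A\cup S$. Choose $p\geq 1$ such that $F=f^p$ fixes the periodic points in $A$ and sends every other point of $A$ at which it is defined to one of them. The domain of $F$ is the complement of a closed countable set, so it is connected. The map $F$ is a covering over the complement of the finite set $S_F=\bigcup_{i<p}f^i(S)$, where undefined terms are omitted.

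\subsection{Quadratic differentials}

For a meromorphic quadratic differential $Q$ on $\chat$ we write $\|Q\|=\int|Q|$. If $E$ is a finite set with at least three points, $\calq(E)$ is the space of differentials with at most simple poles, all in $E$. Its dimension is $\#E-3$. The push-forward of $Q$ is $F_*Q=\sum_h h^*Q$, where $h$ runs over the local branches of $F^{-1}$. By change of variables,
\begin{equation}\label{cov}
\int_X\sum_h|h^*Q|=\int_{F^{-1}(X)}|Q|
\end{equation}
for every measurable set $X$. In particular $F_*$ does not increase the norm.

\begin{definition}[Pair]
We call $(F,Q)$ a \emph{pair of size $d$} if
\begin{enumerate}[\rm (i)]
\item $F$ is M\"obius conjugate to an iterate of a finite type map, and $\#S_F\le d$;
\item $Q\not\equiv0$ has at most $d$ poles, each simple or double;
\item every double pole $a$ is a fixed point of $F$ with $0<|F'(a)|\le1$.
\end{enumerate}
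We write $c(a)$ for the coefficient of $dz^2/z^2$ at $a$, which does not depend on the local coordinate. The \emph{defect} of the pair is $\eps=\|Q-F_*Q\|$.
\end{definition}

Let $g$ be the inverse branch that fixes a double pole $a$. Then $g^*Q$ has the same leading coefficient as $Q$. Over a small neighborhood of any point, all branches other than these take their values away from the double poles. By \eqref{cov} their sum converges and is integrable. Hence $F_*Q$ is meromorphic on $\chat$ and the defect is finite.

\begin{lemma}[Mass balance; compare \cite{E1}]\label{mass}
For a pair $(F,Q)$ with defect $\eps$, define the non-negative density
\[
e=\sum_h\Big(|h^*Q|-\Re\frac{h^*Q\cdot\overline Q}{|Q|}\Big).
\]
Then, summing over the double poles,
\[
\int_{\chat} e+2\pi\sum_a|c(a)|\log\frac1{|F'(a)|}\le\eps .
\]
Moreover $\int_X\sum_h|h^*Q|\le\int_X|Q|+2\eps$ for every measurable set $X$.
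\end{lemma}

\begin{proof}
Let $U$ be a union of small round disks centered at the double poles, and let $g(U)$ be the union of their images under the branches that fix the centers. The preimage of $\chat\setminus U$ is disjoint from $g(U)$. So \eqref{cov} gives
\[
\int_{\chat\setminus U}e\le\int_{\chat\setminus g(U)}|Q|-\int_{\chat\setminus U}|Q|+\eps .
\]
As the disks shrink, the difference of the two integrals on the right tends to $-2\pi\sum|c(a)|\log(1/|F'(a)|)$. This proves the first inequality. The second follows from $\sum_h|h^*Q|\le e+|Q|+|Q-F_*Q|$.
\end{proof}

Let $\cald$ be the space of differentials that have at most simple poles on $A\setminus C$, at most double poles on $C$, no other poles, and the same coefficient $c_j(Q)$ of $dz^2/z^2$ at all points of $C_j$. As above, the double poles cancel in
\[
\nabla Q:=Q-f_*Q,
\]
so $\nabla$ maps $\cald$ into $\calq(B)$. Put $d=p\cdot\#B$. For non-zero $Q\in\cald$, $(F,Q)$ is a pair of size $d$, and
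\begin{equation}\label{tele}
Q-F_*Q=\sum_{i<p}f_*^i\nabla Q,\qquad\text{so that}\qquad \eps\le p\,\|\nabla Q\| .
\end{equation}

\begin{lemma}[Transversality; Epstein]\label{iso}
The map $\nabla:\cald\to\calq(B)$ is an isomorphism. Every singular value that is counted in $N$ has an infinite orbit. In particular, no singular orbit meets $C$.
\end{lemma}

\begin{proof}
For rational maps $\nabla$ is injective by \cite{E1}, because a map with a non-repelling cycle is not a Latt\`es map. Let $f$ be transcendental, and suppose that $\nabla Q=0$ with $Q\not\equiv0$. By Lemma \ref{mass}, $e=0$. On a small disk each meromorphic function $h^*Q/Q$ is then real and non-negative, so it is a constant $\kappa_h>0$. The identity $Q=\kappa_hF^*Q$ extends to the whole domain of $F$, so $\kappa_h$ does not depend on $h$. This is impossible, since there are infinitely many branches and $\sum\kappa_h=1$.

Now $\dim\cald\ge\#A-3+N$, while $\dim\calq(B)=\#A-3+\#(B\setminus A)$ and $\#(B\setminus A)\le N$. Hence $\nabla$ is onto and $\#(B\setminus A)=N$. The same count shows that no map has more than $N$ non-repelling cycles with non-zero multiplier. If one of the $N$ singular values had a finite orbit, we could add this orbit to $A$ and get $\#(B\setminus A)<N$, a contradiction.
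\end{proof}

\subsection{The deformation}\label{deform}

For $j\le k$ let $p_j$ be the period of $C_j$, let $e^{w_j^0}$ be its multiplier, and let $\zeta$ be a Koenigs coordinate at one of its points. The Beltrami form $\zeta\,d\bar\zeta/(\bar\zeta\,d\zeta)$ extends to an $f$-invariant form $\mu_j$ that has modulus one almost everywhere in the basin of $C_j$ and vanishes elsewhere. For $w\in\H^k$ let $\phi_w$ be the quasiconformal map with Beltrami form
\[
\sum_{j\le k}\frac{\alpha_j}{2+\alpha_j}\,\mu_j,\qquad \alpha_j=\frac{w_j-w_j^0}{\Re w_j^0},
\]
and put $f_w=\phi_w\circ f\circ\phi_w^{-1}$. We normalize $\phi_w$ to fix three chosen points of $A$, one of which is $\infty$ if $f$ is transcendental. In Koenigs coordinates $\phi_w$ is the map $\zeta\mapsto\zeta|\zeta|^{\alpha_j}$. Hence $\phi_w(C_j)$ has multiplier $e^{w_j}$, and the same construction based at $f_w$ gives the same family.

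The other multipliers do not change. For an attracting cycle this holds because $\phi_w$ is conformal in its basin. The multiplier of an indifferent cycle is a holomorphic function of $w$ of modulus one, so it is constant. Thus every $f_w$ is saturated. We transport all marked sets by $\phi_w$ and keep their names.

Let $E$ be a set with $S\subset E\subset B$ that contains the three chosen points, and their images where these are defined. The class of $\phi_w$ defines a holomorphic map
\[
\tau:\H^k\to\Teich(\chat,E).
\]
We use the Teichm\"uller metric on this finite-dimensional space. It is complete, bounded sets are relatively compact, and the tangent vector given by a Beltrami form $\mu$ has norm $\sup\{|\int\mu q|:q\in\calq(E),\ \|q\|=1\}$; see \cite{H}.

\begin{lemma}[Convergence of the maps]\label{conv}
If $\tau(w_n)$ converges, then $f_{w_n}$ converges in $M_f$, and the limit depends only on $\lim\tau(w_n)$.
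\end{lemma}

\begin{proof}
Choose quasiconformal maps $\chi_n$, isotopic to $\phi_{w_n}$ relative to $E$, whose Beltrami forms converge in $L^\infty$. The map $f$ is a covering over $\chat\setminus E$, so the isotopy lifts. We obtain homeomorphisms $\psi_n$ with $f_{w_n}=\chi_n\circ f\circ\psi_n^{-1}$ that agree with $\phi_{w_n}$ on $f^{-1}(E)$, and at $\infty$ if $f$ is transcendental. So $\psi_n$ fixes the three chosen points. Its Beltrami form is the pullback by $f$ of that of $\chi_n$. Therefore both $\chi_n$ and $\psi_n$ converge. The last claim follows by interlacing two sequences.
\end{proof}

\begin{lemma}[Speed]\label{speed}
For $j\le k$,
\[
\Big\|\frac{\partial\tau}{\partial w_j}(w)\Big\|\le\pi\sup\big\{|c_j(Q)| : Q\in\cald,\ \nabla Q\in\calq(E),\ \|\nabla Q\|=1\big\},
\]
where $\cald$ and $\nabla$ refer to $f_w$.
\end{lemma}

\begin{proof}
We may take $f_w$ as the base map. The tangent vector is then given by $\mu_j/(2\Re w_j)$. Let $q\in\calq(E)$ with $\|q\|=1$. By Lemma \ref{iso}, $q=\nabla Q$ for some $Q\in\cald$. Let $U$ be as in the proof of Lemma \ref{mass}. By \eqref{tele} and the invariance of $\mu_j$,
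\[
p\int\mu_jq=\int\mu_j(Q-F_*Q)=\lim\Big(\int_{\chat\setminus U}\mu_jQ-\int_{\chat\setminus F^{-1}(U)}\mu_jQ\Big),
\]
where the limit is taken as $U$ shrinks. The $|Q|$-mass of $F^{-1}(U)\setminus g(U)$ tends to zero. So does the mass of the symmetric difference of $U$ and $g(U)$ near an indifferent point. Near the other attracting cycles $\mu_j$ vanishes. Near each of the $p_j$ points of $C_j$, the mass of this symmetric difference tends to $2\pi|c_j|\,(p/p_j)|\Re w_j|$. Hence $|\int\mu_jq|\le2\pi|c_j||\Re w_j|$.
\end{proof}

\section{Continuation of inverse branches}\label{branches}

Let $(F,Q)$ be a pair of size $d$. In an affine coordinate we identify $Q$ with a rational function $\kappa\prod(z-z_i)/\prod(z-z'_i)$, which has at most $2d$ zeros and at most $2d$ poles. By Jensen's formula, the geometric mean of $|Q|$ on the circle $|z|=r$ is
\begin{equation}\label{mean}
M(r)=|\kappa|\,\frac{\prod\max(r,|z_i|)}{\prod\max(r,|z'_i|)} .
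\end{equation}
Consequently, a sequence of such differentials for which $M(r)$ stays bounded away from $0$ and $\infty$, for some fixed $r$, has a subsequence that converges outside a finite set to a non-zero meromorphic differential.

The next lemma is a limiting form of the no-cancellation argument in the proof of Thurston's theorem \cite{DH}. The maps $F_n$ in it need not converge.

\begin{lemma}[Continuation]\label{cont}
Let $(F_n,Q_n)$ be pairs of size $d$ whose defects tend to zero. Suppose that $Q_n\to Q_\infty\not\equiv0$ locally uniformly outside a finite set $Y$, which contains the zeros and poles of $Q_\infty$ and all limit points of the sets $S_{F_n}$. Let $g_n$ be branches of $F_n^{-1}$ on a disk $D\subset\chat\setminus Y$ that converge to a non-constant map $m$. Then:
\begin{enumerate}[\rm (a)]
\item $m^*Q_\infty=\kappa\,Q_\infty$ for some constant $\kappa>0$.
\item If $\kappa=1$, then $m$ is a M\"obius transformation. Moreover, let $V$ be the complement of small closed disks around the points of $Y$. For large $n$, $g_n$ extends to a single-valued branch of $F_n^{-1}$ on $V$, and $g_n\to m$ on $V$.
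\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma \ref{mass} and Fatou's lemma,
\[
\int_D\Big(|m^*Q_\infty|-\Re\frac{m^*Q_\infty\cdot\overline{Q_\infty}}{|Q_\infty|}\Big)=0 .
\]
So the meromorphic function $m^*Q_\infty/Q_\infty$ is real and non-negative. It is therefore a constant, and this constant is not zero.

(b) Cover a path in $\chat\setminus Y$ that starts in $D$ by a chain of small disks. For large $n$, the branch $g_n$ continues along the chain and is univalent on each disk. If univalent maps on a disk converge to a non-constant map on a subdisk, then they converge on the whole disk, by the theorems of Montel and Vitali. Hence $m$ continues along the path as the limit of $g_n$, and the identity $m^*Q_\infty=Q_\infty$ persists.

Suppose that continuation along some loop changes $g_n$ for infinitely many $n$. On a small disk $D'\Subset D$ we then have two different branches, each of which pulls $Q_n$ back to a differential converging to $Q_\infty$ almost everywhere. Along these $n$,
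\[
\liminf\int_{D'}\sum_h|h^*Q_n|\ge2\int_{D'}|Q_\infty| ,
\]
which contradicts the last inequality of Lemma \ref{mass}. The fundamental group of $V$ is finitely generated, so $g_n$ is single-valued on $V$ for large $n$. A single-valued inverse branch is injective. Hence $m$ is univalent on $\chat\setminus Y$, and so it is a M\"obius transformation.
\end{proof}

\section{Entire functions. Proof of Theorem A.}\label{entire}

In this section the constants implied by $\lesssim$ and $\asymp$ depend only on $d$. We write $D_r=\{|z|<r\}$.

\subsection{The first singularity of the inverse branch}

\begin{lemma}[Size at the radius of convergence]\label{radius}
There is $\eta=\eta(d)\in(0,1/2)$ with the following property. Let $(F,Q)$ be a pair of size $d$ and defect $\eps$, where $F$ is transcendental entire, $F(0)=0$ and $1-\eta\le|F'(0)|\le1$. Let $R$ be the radius of convergence of the inverse branch $g$ that fixes $0$. Then
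\[
R^2M(R)\lesssim\eps .
\]
\end{lemma}

\begin{proof}
Since $F\circ g$ is the identity, $g$ is univalent on $D_R$. Since $F$ is not affine, $R$ is finite. Suppose that the lemma fails. After rescaling $z$ and multiplying $Q$ by a constant, we obtain pairs $(F_n,Q_n)$ with
\[
R_n=1,\qquad M_n(1)=1,\qquad |F_n'(0)|\to1,\qquad\eps_n\to0 .
\]
Pass to a subsequence such that $Q_n\to Q_\infty\not\equiv0$, the sets $S_{F_n}$ converge, and $g_n\to m$ on $\D$. Here $m$ is univalent, $m(0)=0$ and $|m'(0)|=1$.

By Lemma \ref{cont}(a), $m^*Q_\infty=\kappa Q_\infty$ with $\kappa>0$. If $Q_\infty$ has order $l$ at the origin, comparing leading terms gives $\kappa=m'(0)^{l+2}$. Hence $\kappa=1$. By Lemma \ref{cont}(b), for large $n$ the branch $g_n$ is single-valued on a domain $V$ that contains a circle $|z|=r$ with $r>1$.

The image of this circle is a Jordan curve in $\C$ on which the entire function $F_n$ is injective. By the argument principle, $F_n$ maps the inside of the curve conformally onto $D_r$. The inverse of this conformal map agrees with $g_n$ on the circle, and hence on the connected set $V\cap D_r$. So it extends $g_n$ from $\D$ to $D_r$, which contradicts $R_n=1$.
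\end{proof}

\subsection{The estimate near a fixed point}

Let $f$ be saturated and transcendental entire. A transcendental function with bounded singular set has infinitely many repelling fixed points \cite{LZ}. Let $b$ be one that is not a singular value, and choose $b'\ne b$ with $f(b')=b$. Let $A$ consist of $C$, the trapped singular orbits and the points $b,b',\infty$. We normalize $\phi_w$ at these three points and take
\[
E=S\cup\{b,b'\}.
\]
The cycles $C_j$ are left out of $E$ on purpose, because their points may collide at parabolic parameters.

\begin{proposition}[Main estimate]\label{main}
There is $\delta=\delta(d)\in(0,1)$ with the following property. Let $Q\in\cald$ with $\nabla Q\in\calq(E)$ and $\|\nabla Q\|=1$. Let $a\in C$ be attracting, and put $\rho=F'(a)$ and $c=c(a)$. Define
\[
y=\min_J\Big|\sum_{a'\in J}\frac1{1-F'(a')}\Big| ,
\]
where $J$ runs over the subsets of $C$ that contain $a$ and on which $F'\ne1$. Then
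\[
{\rm (a)}\quad |c|\lesssim\frac1{|1-\rho|^2},\qquad\qquad{\rm (b)}\quad |c|\log\frac1{|\rho|}\lesssim y^{-\delta}.
\]
\end{proposition}

\begin{proof}
We may assume that $c\ne0$. Every term $1/(1-F'(a'))$ has positive real part, and $J=\{a\}$ is allowed. Therefore
\begin{equation}\label{ybounds}
\Re\frac1{1-\rho}\le y\le\frac1{|1-\rho|}.
\end{equation}
By \eqref{tele} we have $\eps\lesssim1$, so Lemma \ref{mass} gives $|c|\log(1/|\rho|)\lesssim1$. This proves (a) and (b) when $|\rho|<1-\eta$, and it proves (b) when $y$ is bounded.

Assume from now on that $|\rho|\ge1-\eta$. Choose an affine coordinate in which $a=0$ and $R=1$. By Lemma \ref{radius} and \eqref{mean},
\begin{equation}\label{Mbound}
M(r)\lesssim r^{-2d}\qquad(0<r\le1).
\end{equation}
Call a radius $r$ \emph{good} if $b$ and all zeros and poles of $Q$ are at distance at least $\gamma r$ from the circle $|z|=r$. For a suitable $\gamma=\gamma(d)\in(0,1)$, every interval $[s,2s]$ contains a good radius. Within distance $\gamma r/2$ of a good circle,
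\begin{equation}\label{good}
|Q|\asymp M(r),\qquad|Q'|\lesssim M(r)/r,\qquad|Q''|\lesssim M(r)/r^2 .
\end{equation}

\medskip\noindent\emph{Step 1: the poles near the origin.}
By Koebe's theorem, $F$ maps $D_{1/4}$ univalently into $\D$. By the Schwarz lemma, $|F(z)|\le4|z|$ there. If $z\in A\cap D_{1/16}$, then $F(z)\in D_{1/4}$ and $F(F(z))=F(z)$, so $F(z)=z$ by injectivity. Also $F'(z)\ne0$. Hence every pole of $Q$ in $D_{1/16}$ is a fixed point of $F$ and lies in $C\cup\{b\}$. Put
\[
\xi(z)=F(z)-z,\qquad\Theta=\xi^2Q,\qquad H=F^*Q-Q .
\]
The function $\Theta$ is holomorphic in $D_{1/16}$, and $\Theta(0)=c\,(1-\rho)^2$. On a good circle with radius in $[1/200,1/100]$ we have $|\Theta|\lesssim1$. The maximum principle now gives (a).

\medskip\noindent\emph{Step 2: a bound for $H$.}
In $D_{1/100}$ the poles of $H$ lie in $C\cup\{b\}$, and a pole at $b$ is simple. We claim that $H$ is holomorphic at every point $a'\in C$ in this disk. By \eqref{tele}, the poles of $Q-F_*Q$ lie on the forward orbit of $E$. This orbit avoids $C$, by Lemma \ref{iso}. For the same reason $a'\notin S_F$. Moreover, no point of $A$ other than $a'$ is mapped to $a'$ by $F$. So the sum of $h^*Q$ over the branches $h\ne g$ is holomorphic near $a'$. It follows that $g^*Q-Q$ is holomorphic at $a'$, and then so is $H=-F^*(g^*Q-Q)$.

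Let $z$ lie on the good circle of Step 1. The poles of $Q$ in $D_{1/16}$ are fixed by $F$, so by Koebe's distortion theorem $F(z)$ is at a definite distance from them. It is also at a definite distance from the other poles, because $|F(z)|\le1/25$. Hence $|H|\lesssim1$ on this circle. Apply the maximum principle to $(z-b)H$ if $b$ is inside the circle, and to $H$ otherwise. We obtain
\begin{equation}\label{Hbound}
|H(z)|\lesssim1+\frac1{|z-b|}\qquad(z\in D_{1/200}).
\end{equation}

\medskip\noindent\emph{Step 3: local mass balance.}
Let $\delta=1/(9(2d+1))$ and $s=y^{-\delta}$. We may assume that $y$ is large, so that $s$ is small in terms of $d$. By \eqref{ybounds}, $|\xi'(0)|\le1/y\le s$. Since $|\xi''|\lesssim1$ on $D_{1/8}$,
\begin{equation}\label{xibound}
|\xi|\lesssim s^2\quad\text{and}\quad|\xi'|\lesssim s\qquad\text{on }D_{4s}.
\end{equation}
Let $r\in[s/4,2s]$ be a good radius and put $\sigma=\max_{|z|=r}|\xi|$. Then $\sigma\le\gamma r/2$. The symmetric difference of $D_r$ and $F(D_r)$ lies within distance $\sigma$ of the circle $|z|=r$, so its $|Q|$-mass is $\lesssim r\sigma M(r)$.

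Let $U$ be a union of small disks around the double poles in $D_r$. Then
\[
\int_{F(D_r)\setminus F(U)}|Q|-\int_{D_r\setminus U}|Q|=\int_{D_r\setminus U}\big(|F^*Q|-|Q|\big)\le\int_{D_r}|H|\lesssim r ,
\]
by \eqref{Hbound}. As $U$ shrinks, each double pole $a'$ contributes $2\pi|c(a')|\log(1/|F'(a')|)\ge0$ to the left side. Therefore
\begin{equation}\label{flux}
|c|\log\frac1{|\rho|}\lesssim s\,\big(1+\sigma M(r)\big).
\end{equation}
To prove (b) it remains to choose $r$ so that $\sigma M(r)\lesssim1$. There are two cases.

\medskip\noindent\emph{Step 4: the case where $\Theta$ has a zero in $D_s$.}
Take a good radius $r\in[s,2s]$ and write $M=M(r)$. On the circle $|z|=r$, Taylor's formula and \eqref{good} give
\[
H=(1+\xi')^2\,Q(z+\xi)-Q=(2\xi'+\xi'^2)\,Q+(1+\xi')^2\,\xi Q'+O(\sigma^2M/r^2).
\]
Multiply by $\xi$, substitute $2\xi\xi'Q=\Theta'-\xi^2Q'$, and use \eqref{xibound}. The result is
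\[
\xi H=\Big(1+\frac{\xi'}2\Big)\Theta'+O(s\,\sigma^2M/r).
\]
By \eqref{Hbound}, $|H|\lesssim1/r$ on the circle. So $r|\Theta'|\lesssim\sigma+s\sigma^2M$ on the circle, and hence in $D_r$. Since $\Theta$ vanishes at a point of $D_r$,
\[
\sigma^2M\lesssim\max_{|z|=r}|\Theta|\le2r\max_{|z|=r}|\Theta'|\lesssim\sigma+s\,\sigma^2M .
\]
For small $s$ the last term is absorbed on the left, and $\sigma M\lesssim1$.

\medskip\noindent\emph{Step 5: the case where $\Theta$ has no zero in $D_s$.}
Now every zero of $\xi$ in $D_s$ is simple and is a double pole of $Q$. So it is a point of $C$ at which $F'\ne1$, and there are at most $d$ such zeros. Take a good radius $r\in[s/4,s/2]$. By the residue theorem and the definition of $y$,
\[
\Big|\frac1{2\pi i}\int_{|z|=r}\frac{dz}{z-F(z)}\Big|\ge y ,
\]
so $|\xi|\le r/y$ at some point of the circle.

Write $\xi=\beta u$, where $\beta$ is the Blaschke product of $D_s$ with the same zeros as $\xi$. Then $0<|u|\le1$ in $D_s$, and $|\beta|\asymp1$ on the good circle. So $|u|\lesssim1/y$ at some point of that circle. Harnack's inequality for $\log(1/|u|)$ gives $|u|\lesssim y^{-1/9}$ throughout $\overline{D_{s/2}}$. With \eqref{Mbound} we conclude that
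\[
\sigma M(r)\lesssim y^{-1/9}s^{-2d}\le1 .
\]
In both cases \eqref{flux} gives (b).
\end{proof}

\subsection{Integration of the estimate}

\begin{proof}[Proof of Theorem A]
Proposition \ref{main} applies to every $f_w$, with the same constants.

(a) Fix $j\le k$. The multiplier of $F=f_w^p$ at the points of $C_j$ is $\rho=\exp(pw_j/p_j)$. Write $\rho=e^{-v+i\theta}$ with $|\theta|\le\pi$, and suppose that $0<v\le1$. Put
\[
x=\frac{1-|\rho|^2}{|1-\rho|^2}\asymp\frac v{v^2+\theta^2}.
\]
By \eqref{ybounds}, $y\ge(1+x)/2$. So Lemma \ref{speed} and the two parts of Proposition \ref{main} give
\begin{equation}\label{speedbound}
\Big\|\frac{\partial\tau}{\partial w_j}\Big\|\lesssim\frac{\min(x,x^{-\delta})}v ,
\end{equation}
whatever the values of the other coordinates of $w$. The right side is
\[
\lesssim\theta^{-2}\ \text{ if } v\le\theta^2,\qquad
\lesssim\theta^{2\delta}v^{-1-\delta}\ \text{ if }\theta^2\le v\le|\theta|,\qquad
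\lesssim v^{\delta-1}\ \text{ if } v\ge|\theta| .
\]
Its integral over $0<v\le1$ is therefore $\lesssim1$, uniformly in $\theta$.

Given $w\in X$, move the coordinates to the left one at a time until each has $v\ge1$. The image of this path under $\tau$ has length $\lesssim k$. Its endpoint lies in a compact subset of $\H^k$ that depends only on $X$. Hence $\tau(X)$ is bounded, and Lemma \ref{conv} proves (a).

(b) By Lemma \ref{conv}, it suffices to show that $\tau$ has a limit at each point $w^*$ of the imaginary axis. If $\rho\ne1$ at $w^*$, then $\tau$ is Lipschitz near $w^*$ by Proposition \ref{main}(a).

Suppose that $\rho=1$ at $w^*$. The constants may now depend on the fixed multipliers. In each sum that defines $y$, the points of $C_1$ contribute a positive integer multiple of $1/(1-\rho)$, and the other points contribute a bounded amount. So near $w^*$ we have $y\gtrsim1/t$, where $t=|w-w^*|$. Proposition \ref{main} gives
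\[
\|\tau'(w)\|\lesssim\min\Big(\frac1{t^2},\ \frac{t^\delta}{|\Re w|}\Big).
\]
Along the horizontal line that ends at $w^*$ this is at most $t^{\delta-1}$. So $\tau$ has a limit $\tau^*$ along that line, and $\tau(w^*-t)$ is within distance $O(t^\delta)$ of $\tau^*$.

Now join any $w$ with $|w-w^*|=t$ to $w^*-t$, first horizontally and then vertically. The image of the horizontal segment has length $\lesssim\int_0^t\min(t^{-2},t^\delta/u)\,du\lesssim t^\delta\log(1/t)$. The image of the vertical segment has length $\lesssim t^\delta$. Hence $\tau(w)\to\tau^*$ as $w\to w^*$.
\end{proof}

\section{Meromorphic and rational maps. Proof of Theorem B.}\label{general}

When $F$ has poles, an inverse branch that is single-valued on a circle need not extend inside it. We use instead the symmetry $m^*Q_\infty=Q_\infty$ given by Lemma \ref{cont}. In the absence of resonances it forces $Q_\infty$ to be a flat cylinder, and we follow this cylinder from one scale to the next.

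\begin{proposition}[Uniform transversality]\label{nonres}
For every $d$ and every $\eta>0$ there is a constant $K$ with the following property. Let $(F,Q)$ be a pair of size $d$ and defect $\eps$, and let $a$ be a double pole with multiplier $\rho$. Suppose that $|\rho^l-1|\ge\eta$ for $1\le l\le3d$, and that $|\rho\,F'(a')-1|\ge\eta$ for every other double pole $a'$. Then $|c(a)|\le K\eps$.
\end{proposition}

\begin{proof}
Otherwise there are such pairs $(F_n,Q_n)$, with distinguished double poles $a_n$, for which $c(a_n)=1$ and $\eps_n\to0$. We pass to subsequences freely. By Lemma \ref{mass} we may assume that the multipliers $\rho_n$ converge to a point $\rho$ of the unit circle. Then $\rho^l\ne1$ for $1\le l\le3d$.

Let $Y_n$ consist of $S_{F_n}$, the zeros and poles of $Q_n$, and their images under $F_n$ where these are defined. The cardinality of $Y_n$ is bounded. By a \emph{neck} we mean the following data, given for each $n$.
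\begin{enumerate}[\rm (i)]
\item A M\"obius coordinate $z$ in which $a_n=0$ and $\infty$ is a pole of $Q_n$.
\item An annulus $W_n=\{r_n<|z|<R_n\}$, disjoint from $Y_n$, such that $0\le r_n<R_n\le\infty$, $r_n/R_n\to0$, and $R_n$ is the modulus of a point of $Y_n$.
\item A single-valued branch $g_n$ of $F_n^{-1}$ on $W_n$, such that $g_n(z)/z$ and $z^2Q_n(z)$ have single-valued logarithms on $W_n$. The exponentials of the means of these logarithms over a circle $|z|=r$ in $W_n$ are required to tend to $1/\rho$ and to $1$, respectively.
\end{enumerate}
By the choice of $Y_n$, the two functions in (iii) have no zeros or poles in $W_n$, so the means do not depend on $r$. The \emph{depth} of the neck is the number of points of $Y_n$ with $|z|\le r_n$. We may assume that it does not depend on $n$.

A first neck is obtained by placing any other pole of $Q_n$ at $\infty$, taking for $W_n$ the largest punctured disk about $0$ that avoids $Y_n$, and taking for $g_n$ the branch that fixes $a_n$. We show that every neck gives a deeper one. This is a contradiction, because the depth is bounded.

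\medskip\noindent\emph{The radius $R_n$ is finite.}
Suppose that $R_n=\infty$. The univalent map $g_n$ then extends meromorphically to $\infty$. The winding numbers in (iii) vanish, so $g_n$ has a simple pole there and $Q_n$ has a double pole there. Thus $\infty$ is a fixed point of $F_n$, and $g_n$ is the branch that fixes it. Its multiplier is $\lim_{z\to\infty}g_n(z)/z$, which tends to $1/\rho$ by (iii). For large $n$ this contradicts the hypothesis. So we may rescale to have $R_n=1$, and then $r_n\to0$.

\medskip\noindent\emph{The limit at this scale.}
We may assume that $Y_n$ converges to a finite set $Y$. It contains $0$, $\infty$ and a point of the unit circle. By (iii) and \eqref{mean}, we may also assume that $Q_n\to Q_\infty\not\equiv0$ outside $Y$. On $\D\setminus\{0\}$ the function $z^2Q_\infty$ has a single-valued logarithm with mean zero. Hence $Q_\infty$ has a double pole at $0$ with coefficient $1$.

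The maps $g_n$ are univalent and omit $0$ and $\infty$, so they form a normal family on $\D\setminus\{0\}$. By (iii), a limit $m$ is neither $0$ nor $\infty$, and it winds once around the origin. So it is univalent and extends to $\D$ with $m(0)=0$ and $m'(0)=1/\rho$. Lemma \ref{cont}(a) gives $m^*Q_\infty=\kappa Q_\infty$, and comparing the double poles gives $\kappa=1$. By Lemma \ref{cont}(b), $m$ is a M\"obius transformation, and $g_n$ extends and converges to $m$ away from $Y$.

Since $m'(0)=1/\rho\ne1$, the map $m$ has a second fixed point $o$. Every other orbit of $m$ has more than $3d$ points. The zeros and poles of $Q_\infty$ form an $m$-invariant set with at most $3d$ points, so they lie in $\{0,o\}$. In a coordinate where $o=\infty$ we therefore have
\[
Q_\infty=\frac{dz^2}{z^2},\qquad m(z)=z/\rho .
\]

\medskip\noindent\emph{The next neck.}
Some pole of $Q_n$ converges to $o$. Change coordinates by a convergent sequence of M\"obius maps that fix $0$ and send this pole to $\infty$. Let $r'$ be larger than the moduli of all finite points of $Y$ in the new coordinate. Let $R_n'$ be the least modulus of a point of $Y_n$ outside $\{|z|\le r'\}$. Then $R_n'\to\infty$.

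For large $n$, the branch $g_n$ is single-valued on the circle $|z|=2r'$. So it extends to the annulus $\{r'<|z|<R_n'\}$, which contains no point of $S_{F_n}$. On that circle $g_n(z)/z\to1/\rho$ and $z^2Q_n\to1$ uniformly. Hence these annuli form a neck.

The disk $\{|z|\le r'\}$ contains all points of $Y_n$ that do not converge to $o$. These include all the points counted in the old depth, which converge to $0$. They also include at least one more point, since $Y$ has at least three points. So the depth has increased.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $A$ consist of $C$, the trapped singular orbits and, if $f$ is transcendental, the point $\infty$. If necessary, add one or two iterated preimages of $C_1$, so that $\#A\ge3$. Take $E=B$ and $L=3dp$. We may choose $p$ in terms of $\#A$, so $L$ depends only on the stated data.

The multiplier of $F$ on a cycle $C_j$ of period $p_j$ is the $(p/p_j)$-th power of the multiplier of the cycle. So there is $\eta>0$ such that, for $w$ near $w^*$, the hypotheses of Proposition \ref{nonres} hold for $f_w^p$ at every double pole in $C_1\cup\dots\cup C_k$. By \eqref{tele} and Lemma \ref{speed}, $\tau$ is Lipschitz near $w^*$. Therefore $\tau(w)$ converges as $w\to w^*$, and $f_w$ converges by Lemma \ref{conv}.

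Since $A\subset E$, the points of $A$ converge to distinct points. In the transcendental case the points of $C$ thus stay away from $\infty$. The claims about periods and multipliers follow from the locally uniform convergence of $f_w$.
\end{proof}

\section{Shell components. Proof of Corollary C.}\label{shell}

Let $f$ be a map in $\Omega$. By the definition of a dynamically natural slice, $f$ has as many non-repelling cycles as it has finite singular values. Each superattracting cycle contains a trapped singular value. So there are at least $N$ non-repelling cycles with non-zero multiplier, and $f$ is saturated.

Let $C_1$ be the cycle that attracts the free asymptotic value, and take $k=1$. The local inverses of the multiplier map of $\Omega$ are constructed in \cite[Section 6]{FK} by quasiconformal surgery in the basin of $C_1$, and one may use the deformation of Section \ref{deform} for this purpose. Hence, for the appropriate choice of $w^0_1$, the map with parameter $\varphi(w)$ is affinely conjugate to $f_w$. The internal ray of angle $\theta$ is the image under $\varphi$ of the horizontal line that ends at $2\pi i\theta$.

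The multipliers $\rho_i$ with $i>1$ have modulus less than one or are roots of unity. So the hypothesis of Theorem B can fail at $w^*=2\pi i\theta$ only when $e^{2\pi i\theta}$ belongs to a finite set of roots of unity. This gives the integer $L'$. For entire maps, Theorem A(b) gives convergence for every $\theta$. If $\Lambda$ is complete, the rays land in $\Lambda$ by definition.

Finally, let $\Lambda$ be complete and entire. By \cite[Theorem D and Section 6]{FK}, $\varphi$ extends continuously to the closure of $\H$ in the sphere, and $\varphi(\infty)=\infty$. We have just shown that $\varphi(i\R)\subset\Lambda$. Therefore $\partial\Omega\cap\C=\varphi(i\R)$ is a single curve that tends to infinity in both directions. \qed

\section{Examples}\label{examples}

\begin{example}[Exponential maps]
Every map in the natural family of $e^z+\la$ has the form $\alpha e^{\beta z}+\kappa$ with $\alpha\beta\neq0$. Its derivative at the asymptotic value is a continuous, non-vanishing invariant of affine conjugacy, and it equals $e^\la$ for $e^z+\la$. So the slice is complete. Corollary C gives a proof without combinatorics that the boundary of each hyperbolic component is connected, the conjecture settled in \cite{RS}.
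\end{example}

\begin{example}[Two singular values]
Consider a map $\la\cos z+\kappa$ with two attracting cycles that are not superattracting. It is saturated, with $N=2$. By Theorem A, $\log|\la|$ and $\Im\kappa$ stay bounded under the deformation as long as the logarithms of the two multipliers stay bounded. The theorem applies in the same way to the maps $\la\exp(e^z)+\kappa$, which have infinite order.
\end{example}

\begin{example}[Resonances]\label{tan}
Theorem A is false for meromorphic maps. Given $\zeta$ with $y=\Im\zeta>0$, there are unique numbers $\la>0$ and $\kappa\in\R$ such that $f(z)=\la\tan z+\kappa$ fixes $\zeta$. The multiplier is
\[
\rho=\frac{\la}{\cos^2\zeta}=\frac{2y}{\sinh2y}\cdot\frac{\overline{\cos\zeta}}{\cos\zeta}.
\]
Thus $\zeta$ and $\bar\zeta$ are attracting, and $f$ is saturated with $N=2$. For $w=(w_1,\overline{w_1})$ the deformation commutes with complex conjugation, so $f_w$ is affinely conjugate to a map of the same form.

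Let $w_1\to2\pi i\theta$ with $\theta\in\R\setminus\Z$. Then $y\to0$, so $\Im\cos\zeta\to0$. Since $\rho$ stays away from $1$, this forces $\cos\zeta\to0$, and hence $\la\to0$. But $-8\la^2$ is the product of the constant Schwarzian derivative and the square of the difference of the asymptotic values. This product is invariant under affine conjugacy, and it is continuous and non-zero on $M_f$. So $f_w$ has no limit in $M_f$. The limiting multipliers satisfy $\rho_1\rho_2=1$, which is one of the relations excluded in Theorem B.
\end{example}

\begin{thebibliography}{ABF2}
\small

\bibitem[ABF1]{ABF1} M.~Astorg, A.~M.~Benini and N.~Fagella, \emph{Bifurcation loci of families of finite type meromorphic maps}, arXiv:2107.02663.

\bibitem[ABF2]{ABF2} M.~Astorg, A.~M.~Benini and N.~Fagella, \emph{A universal model for the bifurcations of asymptotic values}, arXiv:2603.15466.

\bibitem[CJK]{CJK} T.~Chen, Y.~Jiang and L.~Keen, \emph{Slices of parameter space for meromorphic maps with two asymptotic values}, arXiv:1908.06028.

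\bibitem[CK]{CK} T.~Chen and L.~Keen, \emph{Dynamics of the meromorphic families $f_\la=\la\tan^pz^q$}, arXiv:2106.06812.

\bibitem[DH]{DH} A.~Douady and J.~H.~Hubbard, \emph{A proof of Thurston's topological characterization of rational functions}, Acta Math. 171 (1993), 263--297.

\bibitem[DL]{DL} D.~Dudko and Y.~Luo, \emph{Sierpinski carpet hyperbolic components of disjoint type are bounded}, preprint.

\bibitem[E1]{E1} A.~L.~Epstein, \emph{Infinitesimal Thurston rigidity and the Fatou--Shishikura inequality}, arXiv:math/9902158.

\bibitem[E2]{E2} A.~L.~Epstein, \emph{Bounded hyperbolic components of quadratic rational maps}, Ergodic Theory Dynam. Systems 20 (2000), 727--748.

\bibitem[EL]{EL} A.~Eremenko and M.~Lyubich, \emph{Dynamical properties of some classes of entire functions}, Ann. Inst. Fourier 42 (1992), 989--1020.

\bibitem[FK]{FK} N.~Fagella and L.~Keen, \emph{Stable components in the parameter plane of transcendental functions of finite type}, arXiv:1702.06563.

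\bibitem[G]{G} L.~Geyer, \emph{Linearizability of saturated polynomials}, arXiv:1507.02666.

\bibitem[H]{H} J.~H.~Hubbard, \emph{Teichm\"uller theory and applications to geometry, topology, and dynamics}, Vol.~1, Matrix Editions, 2006.

\bibitem[HSS]{HSS} J.~H.~Hubbard, D.~Schleicher and M.~Shishikura, \emph{Exponential Thurston maps and limits of quadratic differentials}, J. Amer. Math. Soc. 22 (2009), 77--117.

\bibitem[LZ]{LZ} J.~K.~Langley and J.~H.~Zheng, \emph{On the fixpoints, multipliers and value distribution of certain classes of meromorphic functions}, Ann. Acad. Sci. Fenn. Math. 23 (1998), 133--150.

\bibitem[L]{L} G.~Levin, \emph{Multipliers of periodic orbits in spaces of rational maps}, Ergodic Theory Dynam. Systems 31 (2011), 197--243.

\bibitem[NP]{NP} H.~Nie and K.~M.~Pilgrim, \emph{Bounded hyperbolic components of bicritical rational maps}, J. Mod. Dyn. 18 (2022).

\bibitem[QW]{QW} W.~Qiu and L.~Wang, \emph{Hyperbolic components of cosine family with a fixed critical point}, arXiv:2603.10554.

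\bibitem[RS]{RS} L.~Rempe and D.~Schleicher, \emph{Bifurcations in the space of exponential maps}, Invent. Math. 175 (2009), 103--135.

\end{thebibliography}

\end{document}
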